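\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\por}{por}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{Uncertainty principle for mean porous measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Mean porosity, packing dimension, fractal uncertainty principle,
semiclassical measures}
\subjclass[2020]{28A80, 42A38, 58J51}

\begin{abstract}
We prove a fractal uncertainty principle for mean porous measures on the line.
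It holds whenever the proportions of porous scales of the two measures add up
to more than one, and this threshold is sharp. The result contains both the
theorem of Bourgain and Dyatlov on porous sets and the drop of packing
dimension for mean porous measures on the line. The same method shows that a
semiclassical measure on a compact hyperbolic surface is at most half porous
along horocycles. Consequently, it gives mass at least $\frac12$ to dense
geodesics. We also prove that its Liouville component weighs at least as much
as its part of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A set which has a sizeable hole near each of its points and at each small
scale ought to be small. The classical way of making this precise is to bound
its dimension, as Mattila \cite{M} and Salli \cite{Sa} did for porous sets.
Koskela and Rohde \cite{KR} found that holes at a positive proportion of the
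scales suffice, and called such sets mean porous. The corresponding notions for
measures come from \cite{EJJ,BS}. Beliaev, J\"arvenp\"a\"a, J\"arvenp\"a\"a,
K\"aenm\"aki, Rajala, Smirnov and Suomala \cite{BJ} estimated the packing
dimension of measures with large mean porosity, and Shmerkin \cite{Sh} settled
the case of small mean porosity. K\"aenm\"aki, Sahlsten and Shmerkin \cite{KSS}
then reduced the optimal estimate to the corresponding one for porous sets.

Porosity has a second consequence, which size alone does not explain. The
fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}, formulated for
porous sets in \cite{DJ}, says that a function and its Fourier transform cannot
both be concentrated on porous subsets of the line. For quantitative and higher
dimensional versions, see \cite{JZ,Co,JZZ}. These results require holes at all
scales. The variant in \cite{DJN} allows a shorter range of consecutive scales,
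but the range must be the same at all points.

In this paper we show that mean porosity is enough, for measures as well as for
sets. If the holes occur at proportions $p$ and $q$ of the scales, and these
scales depend on the point in an arbitrary way, then the uncertainty principle
holds with a power saving as soon as $p+q>1$ (Theorem \ref{main}). It may fail
when $p+q=1$. The case $p=q=1$ gives the theorem of \cite{BD}, and the case
where one measure is a point mass gives the drop of packing dimension. The
statement for measures cannot be obtained by restricting them to mean porous
sets, since by \cite[Theorem 4.1]{BJ} all such sets may have measure zero.

Our second result concerns the weak limits of Laplace eigenfunctions on a
compact hyperbolic surface, known as semiclassical measures. Rudnick and Sarnak
\cite{RS} conjectured that the Liouville measure is the only one. This is known
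for Hecke eigenfunctions on arithmetic surfaces \cite{L2}. For general surfaces,
Anantharaman and Nonnenmacher \cite{A,AN} proved that the entropy is at least
half of the maximal one, and Dyatlov and Jin \cite{DJ} proved that the support
is full. These results do not exclude that almost every ergodic component lives
on a nowhere dense set. We prove that at least half of the mass is not mean
porous along horocycles, and deduce that at least half of the mass is carried by
dense geodesics. We also show that any mass on closed geodesics, or on other
components of zero entropy, forces a Liouville component of at least the same
weight (Theorem \ref{semi}). For periodic orbits of quantized cat maps the last
statement is due to Faure and Nonnenmacher \cite{FN}; see also \cite{Br}. As far
as we know, all three statements are new for surfaces.

The induction over scales in Section \ref{mainsection} is modelled on that of
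\cite{BD}, and the idea of weights which reward porous scales is taken from
\cite{BJ}. In place of the Beurling--Malliavin theorem, we use Beurling's gap
theorem and a compactness argument. The price is that our exponent is not
explicit. In Section \ref{semisection} we compare an eigenfunction with itself
after a logarithmic time, as in \cite{FN,A,AN,Br}, working with the microlocal
lift of \cite{Z,W,L1}.

Section \ref{definitions} contains the definitions and the classical facts that
we need. In Section \ref{mainsection} we prove the uncertainty principle and
show by an example that its threshold is optimal. Semiclassical measures are
treated in Section \ref{semisection}.

\section{Basic concepts}\label{definitions}

We write $B(x,r)=[x-r,x+r]$ and use the notions of porosity from \cite{BJ}. For
$X\subset\R$, let $\por(X,x,r)$ be the supremum of those $\alpha\ge0$ for which
$B(x,r)\setminus X$ contains an interval $B(z,\alpha r)$. A hole of a Radon
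measure $\mu$ may carry a little mass: $\por(\mu,x,r,\varepsilon)$ is the
supremum of those $\alpha\ge0$ for which $B(x,r)$ contains an interval
$B(z,\alpha r)$ with $\mu(B(z,\alpha r))\le\varepsilon\mu(B(x,r))$. The measure
$\mu$ is \emph{mean $(\alpha,p)$-porous at $x$} if
\[
\liminf_{n\to\infty}\frac1n\#\{1\le j\le n\,:\,
 \por(\mu,x,2^{-j},\varepsilon)\ge\alpha\}\ge p
\]
for every $\varepsilon>0$. It is \emph{mean porous at $x$} if this holds for
some $\alpha,p>0$. Recall that
\begin{equation}\label{locdim}
\limsup_{r\downarrow0}\frac{\log\mu(B(x,r))}{\log r}\le1
\quad\text{for $\mu$-almost all }x.
\end{equation}
The family of half-open dyadic intervals of length $2^{-j}$ is denoted by
$\cD_j$, and $D_j(x)$ is the one containing $x$. If $I$ is a dyadic interval,
$3I$ is the union of $I$ and its two neighbours.

All norms without a subscript are $L^2$-norms or operator norms on $L^2$. We set
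\[
\hat f(\xi)=\int e^{-2\pi ix\xi}f(x)\,dx\quad\text{and}\quad
\cF_hf(y)=h^{-1/2}\hat f(y/h).
\]
A bounded function $F$ is identified with multiplication by $F$, and $G(D)$ is
the Fourier multiplier with symbol $G$. If $I$ and $J$ are intervals with
$|I||J|\le h/8$, then
\begin{equation}\label{lower}
\|\one_Y\cF_h\one_X\|^2\ge\frac{|X\cap I|\,|Y\cap J|}{2h}.
\end{equation}
Indeed, up to factors depending only on $x$ or only on $y$, the argument of
$e^{-2\pi ixy/h}$ stays in $[-\frac\pi4,0]$ on $I\times J$.

For $v\in L^2(\R)$, let $v_{x,\xi}(t)=e^{2\pi i\xi t}v(t-x)$. Plancherel's
theorem gives
\begin{equation}\label{marginals}
\begin{split}
\int|\langle v_{x,\xi},f\rangle|^2\,d\xi&=\int|v(t-x)|^2|f(t)|^2\,dt,\\
\int|\langle v_{x,\xi},f\rangle|^2\,dx&=\int|\hat v(\eta-\xi)|^2|\hat f(\eta)|^2
\,d\eta,
\end{split}
\end{equation}
so that $\iint|\langle v_{x,\xi},f\rangle|^2\,dx\,d\xi=\|v\|^2\|f\|^2$.

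Let $\chi_0,\chi_1,\dots$ be the orthonormal basis of Hermite functions. Then
$\|v\|_*^2=\sum_k(1+k)^2|\langle v,\chi_k\rangle|^2$ defines a continuous norm on
the Schwartz space $\cS$. By the Cauchy--Schwarz inequality, every bounded
seminorm $\mathcal N$ on $L^2(\R)$ satisfies
\begin{equation}\label{hermite}
\mathcal N(v)^2\le\|v\|_*^2\sum_{k=0}^\infty(1+k)^{-2}\mathcal N(\chi_k)^2.
\end{equation}
We will use that $\sum_k(1+k)^{-2}<2$.

An open set $W\subset\R$ is called \emph{wide} if there is $c>0$ such that
$W\cap B(0,r)$ contains an interval of length $cr$ for arbitrarily large $r$.
This property is preserved by affine maps. Finally, we recall Beurling's gap
theorem \cite[Section VII.A.2]{K}.

\begin{theorem}\label{beurling}
Let $0<a_1<b_1<a_2<b_2<\cdots$ with $\sum_i((b_i-a_i)/a_i)^2=\infty$. If a finite
complex measure vanishes on all the intervals $(a_i,b_i)$ and its Fourier
transform vanishes on an interval of positive length, then the measure is zero.
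\end{theorem}

\section{Uncertainty principle for mean porous sets and measures}
\label{mainsection}

The goal of this section is the following theorem. Throughout, $h=2^{-n}$.

\begin{theorem}\label{main}
Let $0<\alpha\le\frac12$ and $0<p,q\le1$ with $p+q>1$. There are $\beta>0$ and
$n_0\in\mathbb N$, depending only on $\alpha$ and $p+q-1$, with the following
properties.
\begin{enumerate}
\item For all Radon measures $\mu$ and $\nu$ on $\R$ there are sets $X_n$ and
$Y_n$, $n\ge n_0$, which are unions of intervals of $\cD_n$ and satisfy
\begin{equation}\label{fup}
\|\one_{Y_n}\cF_h\one_{X_n}\|\le h^\beta.
\end{equation}
Moreover, $\mu$-almost every point at which $\mu$ is mean $(\alpha,p)$-porous
belongs to $X_n$ for all large $n$, and $\nu$-almost every point at which $\nu$
is mean $(\alpha,q)$-porous belongs to $Y_n$ for all large $n$.
\item Let $n\ge n_0$ and $X,Y\subset\R$. Assume that for each $x\in X$ we have
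$\por(X,x,2^{-j})\ge\alpha$ for at least $pn$ values of $j\in\{1,\dots,n\}$, and
that $Y$ has the same property with $q$ in place of $p$. Then \eqref{fup} holds
for the unions $X_n$ and $Y_n$ of those intervals of $\cD_n$ which meet $X$ and
$Y$, respectively.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $\nu=\delta_0$, $q=1$ and any $p>0$. By \eqref{lower}, we have
$|X_n\cap I|\le2h^{2\beta}$ for large $n$ whenever $|I|=\frac18$. Thus the points
where $\mu$ is mean $(\alpha,p)$-porous lie, up to a null set, in a set of
packing dimension at most $1-2\beta$. Apart from the value of the constant, this
is the estimate of \cite{Sh} on the line.
\end{remark}

The condition $p+q>1$ is shown to be necessary in Example \ref{sharp}. We divide
the proof of the theorem into four lemmas. The first one says that a wave packet
can be assembled from pieces which live in the holes.

\begin{lemma}\label{density}
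Let $I$ be a non-empty open interval, $W$ a wide open set, $g\in\cS$ and
$\delta>0$. Then $g=\varphi+\psi+r$, where $\varphi\in C_c^\infty(I)$,
$\hat\psi\in C_c^\infty(W)$ and $\|r\|_*<\delta$.
\end{lemma}

\begin{proof}
We show that the sums $\varphi+\psi$ are dense in $\cS$. By the Hahn--Banach
theorem, it suffices to prove that a tempered distribution $f$ is zero if $f$
vanishes on $I$ and $\hat f$ vanishes on $-W$.

Let $\theta_1,\theta_2\in C_c^\infty(\R)$ be non-zero and supported in
$B(0,|I|/4)$. The Schwartz function $\sigma=(\hat f*\theta_1)\hat\theta_2$ is the
Fourier transform of $(f\check\theta_1)*\theta_2$, which vanishes on an interval.
Moreover, $\sigma$ vanishes on a wide set. After a reflection, if necessary, this
set contains intervals $(a_i,b_i)$ as in Theorem \ref{beurling}, with
$b_i\ge(1+c)a_i$ for some $c>0$. Hence $\sigma=0$. The zeros of $\hat\theta_2$
are isolated, so $\hat f*\theta_1=0$. Letting $\theta_1$ run through an
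approximate identity gives $f=0$.
\end{proof}

The next lemma is an uncertainty principle at a single scale. A function which
avoids the holes cannot have much more than half of its mass at porous
positions and also much more than half of its mass at porous frequencies. The
inequality $F+G(D)\le1+\delta$ is understood in the sense of quadratic forms.

\begin{lemma}\label{single}
Let $l\in\mathbb N$ and $0<\delta<1$. There are integers $m\ge l$ and $M\ge1$ and
a constant $C_0$ with the following property. Let $U$ be a union of dyadic
intervals of length $2^{-l}$, and for $0\le k<M$ let $V_k$ be a union of dyadic
intervals of length $2^{m+k-l}$. Denote by $X_0$ the set of those $x$ for which
$B(x,2)$ contains one of the intervals of $U$. Denote by $Y_0$ the set of those
$\xi$ for which
\[
\#\{0\le k<L\,:\,B(\xi,2^{m+k+1})\text{ contains one of the intervals of }V_k\}
\ge\delta L
\]
for all $1\le L\le M$. Then there are real functions $F$ and $G$ with
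$\|F\|_{C^3}\le C_0$ and $\|G\|_{C^1}\le C_0$ such that $F+G(D)\le1+\delta$ and
\[
F\ge\one_{X_0}-C_0\one_U,\qquad
G\ge(1-\delta)\one_{Y_0}-C_0\sum_{k<M}\one_{V_k}.
\]
\end{lemma}

\begin{proof}
Fix an even function $g\in C_c^\infty(-1,1)$ with $\|g\|=1$. Choose $m\ge l$ so
that $R=2^m$ satisfies $\int_{|\xi|>R}|\hat g|^2\le\delta$. Let $\mathcal I$ be
the finite family of open dyadic intervals of length $2^{-l-2}$ in $(-3,3)$.

Consider all sequences $(I;I_0,I_1,\dots)$ with $I\in\mathcal I$ and
$I_k\in\mathcal I\cup\{\emptyset\}$ such that
$\#\{k<L:I_k\ne\emptyset\}\ge\delta L$ for all $L\ge1$. They form a compact space
in the product topology. For each of them, the set $W=\bigcup_kR2^kI_k$ is wide,
and Lemma \ref{density} gives a decomposition $g=\varphi+\psi+r$ with
$\|r\|_*^2<\delta/6$. As $\spt\hat\psi$ is compact, the same decomposition serves
a neighbourhood of the sequence. We thus obtain an integer $M$ and finitely many
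decompositions $g=\varphi_i+\psi_i+r_i$ with $\|r_i\|_*^2<\delta/6$ such that
for each sequence there is $i$ with
\begin{equation}\label{choice}
\spt\varphi_i\subset I\quad\text{and}\quad
\spt\hat\psi_i\subset\bigcup_{k<M}R2^kI_k.
\end{equation}
The same is true for a finite sequence $(I;I_0,\dots,I_{M-1})$ which satisfies
the counting condition for $L\le M$, since it can be continued by non-empty
intervals.

Let $U'$ and $V_k'$ be the unions of the open middle halves of the intervals of
$U$ and $V_k$. Set $V'=\bigcup_kV_k'$, $X'=X_0+B(0,1)$ and $Y'=Y_0+B(0,R)$. If
$x\in X'$, then $U'-x$ contains some $I\in\mathcal I$. If $\xi\in Y'$, then there
are $I_0,\dots,I_{M-1}$ which satisfy the counting condition and the inclusions
$R2^kI_k\subset V_k'-\xi$. By \eqref{choice}, for each $(x,\xi)\in X'\times Y'$
and $f\in L^2(\R)$ there is $i$ such that
\[
\langle g_{x,\xi},f\rangle=\langle(\varphi_i)_{x,\xi},\one_{U'}f\rangle
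+\langle(\psi_i)_{x,\xi},\one_{V'}(D)f\rangle+\langle(r_i)_{x,\xi},f\rangle.
\]
We square this identity, bound the first two terms by their sums over all $i$,
and apply \eqref{hermite} to the last one. Integration with the help of
\eqref{marginals} gives
\[
\iint_{X'\times Y'}|\langle g_{x,\xi},f\rangle|^2\,dx\,d\xi
\le C_1\int_{U'}|f|^2+C_1\int_{V'}|\hat f|^2+\delta\|f\|^2,
\]
where $C_1=3\sum_i(\|\varphi_i\|^2+\|\psi_i\|^2)$. Since
$\one_{X'}(x)+\one_{Y'}(\xi)\le1+\one_{X'\times Y'}(x,\xi)$, it follows from
\eqref{marginals} that
\[
\int(\one_{X'}*|g|^2-C_1\one_{U'})|f|^2
+\int(\one_{Y'}*|\hat g|^2-C_1\one_{V'})|\hat f|^2\le(1+\delta)\|f\|^2.
\]
Choose functions $\eta$ and $\eta_k$ with $\one_{U'}\le\eta\le\one_U$ and
$\one_{V_k'}\le\eta_k\le\one_{V_k}$ whose $C^3$-norms are bounded in terms of
$l$. Then $F=\one_{X'}*|g|^2-C_1\eta$ and
$G=\one_{Y'}*|\hat g|^2-C_1\sum_k\eta_k$ have all the required properties.
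\end{proof}

Adding these inequalities over the scales would only give information on
averages. The following lemma converts them into an exponential estimate. Its
proof is arranged so that a function of position is moved only past multipliers
which vary slowly on the dual scale.

\begin{lemma}\label{product}
Given $C_0$ and $0<\delta<1$, there is $t>0$ with the following property. Let
$F_j$ and $G_j$, $1\le j\le n$, be real functions such that
$F_j+G_j(D)\le1+\delta$ and
\[
|F_j^{(i)}|\le C_02^{ij}\ \ (0\le i\le3),\qquad|G_j|\le C_0,\qquad
|G_j'|\le C_02^{-j}.
\]
Then $F=\sum_jF_j$ and $G=\sum_jG_j$ satisfy
$\|e^{tF}e^{tG(D)}\|\le e^{t(1+2\delta)n}$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $C_0$, and $t$ is small. Let
$w_j=\exp(t\sum_{i>j}G_i)$ and
\[
T_j=w_j(D)^{-1}e^{t(F_1+\dots+F_j)}e^{tG(D)}.
\]
Then $T_0$ is the identity, $T_n=e^{tF}e^{tG(D)}$ and
\begin{equation}\label{recursion}
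T_j=\bigl(w_j(D)^{-1}e^{tF_j}w_j(D)\bigr)e^{tG_j(D)}\,T_{j-1}.
\end{equation}
Fix $j$, and write $w=w_j$ and $V=(e^{tF_j}-1)/t$. We claim that
\begin{equation}\label{commutator}
\|w(D)^{-1}Vw(D)-V\|\le Ct.
\end{equation}

After a dilation we may assume that $\|V\|_{C^3}\le C$ and that
$|G_{j+i}'|\le C_02^{-i}$ for $i\ge1$. Then
\[
|\log w(\xi)-\log w(\xi')|\le C_0t\sum_{i\ge1}\min\{2,2^{-i}|\xi-\xi'|\}
\le Ct\log(2+|\xi-\xi'|),
\]
and therefore
\begin{equation}\label{weight}
|w(\xi')/w(\xi)-1|\le Ct(1+|\xi-\xi'|).
\end{equation}
For $k\in\mathbb Z$, let $\Pi_k=\one_{[k,k+1)}(D)$. For every $d\ge1$, convolution
with a suitable kernel approximates $V$ uniformly within $Cd^{-3}$ by a function
with spectrum in $(-d,d)$. Hence $\|\Pi_kV\Pi_{k'}\|\le C(1+|k-k'|)^{-3}$. By
\eqref{weight}, we have $w=w(k)(1+O(t))$ on $[k,k+1)$ and
$w(k')/w(k)=1+O(t(1+|k-k'|))$. It follows that
\[
\|\Pi_k(w(D)^{-1}Vw(D)-V)\Pi_{k'}\|\le Ct(1+|k-k'|)^{-2},
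\]
and Schur's test gives \eqref{commutator}.

By \eqref{commutator}, the operator multiplying $T_{j-1}$ in \eqref{recursion}
equals $1+t(F_j+G_j(D))+O(t^2)$. The spectrum of $F_j+G_j(D)$ lies in
$[-2C_0,1+\delta]$. Thus $\|T_j\|\le(1+t(1+\delta)+Ct^2)\|T_{j-1}\|$, and it
remains to take $t\le\delta/C$.
\end{proof}

To deal with sets and measures at the same time, we need some more notation. Fix
$l\in\mathbb N$. A \emph{system of holes} is a sequence $H=(H_j)_{j\ge1}$, where
$H_j$ is a union of intervals of $\cD_{j+l}$. We set
\begin{align*}
P_n(H,x)&=\#\{1\le j\le n-l\,:\,3D_j(x)\cap H_j\ne\emptyset\},\\
N_n(H,x)&=\#\{1\le j\le n-l\,:\,x\in H_j\}.
\end{align*}
Thus $P_n$ counts the scales at which $x$ is near a hole, and $N_n$ counts those
at which it is inside one. Both functions are constant on the intervals of
$\cD_n$.

\begin{lemma}\label{finite}
Let $l\in\mathbb N$ and $0<\delta<1$. There are $\beta,\kappa>0$ and $n_0$ such
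that the following holds for $n\ge n_0$. If $H$ and $K$ are systems of holes and
$p,q\in[0,1]$ satisfy $p+q\ge1+6\delta$, then \eqref{fup} is valid for
\begin{align*}
X_n&=\{x\,:\,P_n(H,x)\ge pn\text{ and }N_n(H,x)\le\kappa n\},\\
Y_n&=\{y\,:\,P_n(K,y)\ge qn\text{ and }N_n(K,y)\le\kappa n\}.
\end{align*}
\end{lemma}

\begin{proof}
Let $m$, $M$ and $C_0$ be given by Lemma \ref{single}, and let $t$ be given by
Lemma \ref{product}. For $y\in\R$, let $S_y$ be the set of scales counted by
$P_n(K,y)$. We call an index $i\in[M,n-m-1]$ \emph{good for $y$} if
$\#(S_y\cap(i-L,i])\ge\delta L$ for all $1\le L\le M$.

Starting from the largest index which is not good and proceeding downwards, we
cover all such indices by disjoint intervals $(i-L,i]\subset(0,n]$ in which $S_y$
has density less than $\delta$. Hence at most $\delta n$ of them belong to $S_y$.
So each $y\in Y_n$ has at least $(q-\delta)n-M-m$ good indices.

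For $1\le j\le n-m-M$, put $i=n-m-j$ and apply Lemma \ref{single} to $U=2^jH_j$
and $V_k=2^{n-j}K_{i-k}$. Undoing the dilation, we obtain functions $F_j$ and
$G_j$ as in Lemma \ref{product} such that
\begin{align*}
F_j(x)&\ge\one_{\{3D_j(x)\cap H_j\ne\emptyset\}}-C_0\one_{H_j}(x),\\
G_j(y/h)&\ge(1-\delta)\one_{\{i\text{ is good for }y\}}
 -C_0\sum_{k<M}\one_{K_{i-k}}(y).
\end{align*}
Let $F$ and $G$ be their sums over $j$. For $x\in X_n$ and $y\in Y_n$ we get
\[
F(x)+G(y/h)\ge(p+q-2\delta)n-2(M+m)-C_0(1+M)\kappa n.
\]
If $\kappa$ is small and $n_0$ is large, this is at least $(1+3\delta)n$.
Consequently,
\[
\|\one_{Y_n}\cF_h\one_{X_n}\|=\|\one_{X_n}\one_{Y_n/h}(D)\|
\le e^{-t(1+3\delta)n}\|e^{tF}e^{tG(D)}\|\le e^{-t\delta n}
\]
by Lemma \ref{product}. We may take $\beta=t\delta/\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta=(p+q-1)/8$, and choose $l$ with $2^{-l}\le\alpha/4$. We use Lemma
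\ref{finite} with $p-\delta$ and $q-\delta$ in place of $p$ and $q$, and we may
assume that $\delta n_0\ge l$.

To prove (2), let $H_j$ be the union of those intervals of $\cD_{j+l}$ which do
not meet $X$. Then $N_n(H,x)=0$ and $P_n(H,x)\ge pn-l\ge(p-\delta)n$ for all
$x\in X$. Defining $K$ in the same way from $Y$ gives the claim.

For (1), choose $\varepsilon>0$ with $\kappa\log_2(1/\varepsilon)>l+2$. Let $H_j$
be the union of those $I\in\cD_{j+l}$ for which
\[
\mu(3I)\le\varepsilon\mu(B(z,2^{1-j}))\quad\text{for all }z\in I.
\]
Suppose that $\por(\mu,x,2^{-j},\varepsilon)\ge\alpha$. Then $B(x,2^{-j})$
contains an interval of length $\alpha2^{-j}$ and of measure at most
$\varepsilon\mu(B(x,2^{-j}))$. This interval contains $3I$ for some
$I\in\cD_{j+l}$, and $I\subset H_j\cap3D_j(x)$. Hence $P_n(H,x)\ge(p-\delta)n$
for all large $n$ if $\mu$ is mean $(\alpha,p)$-porous at $x$.

Next, let $x\in\spt\mu$ satisfy \eqref{locdim}, and write
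$c_j=-\log_2\mu(B(x,2^{-j}))$. This sequence is non-decreasing, and $x\in H_j$
implies that $c_{j+l+1}-c_{j-1}\ge\log_2(1/\varepsilon)$. Summing over $j$ gives
\[
N_n(H,x)\log_2(1/\varepsilon)\le(l+2)(c_{n+1}-c_0)\le(l+2)n+o(n).
\]
Thus $N_n(H,x)\le\kappa n$ for all large $n$. We define $K$ in the same way from
$\nu$. The sets provided by Lemma \ref{finite} then have the properties stated
in (1).
\end{proof}

We finish the section by showing that nothing of this kind holds for $p+q=1$,
however large the holes are. The idea is to use up the porous scales first and
then to spread the measures evenly, so that there is room for a wave packet.

\begin{example}\label{sharp}
Let $0<p<1$ and $q=1-p$, and choose integers $n_k$ with $n_k/n_{k-1}\to\infty$.
Let $\mu$ be the distribution of $\sum_i\omega_i2^{-i}$, where the digits
$\omega_i$ are independent, uniform on $\{0,1\}$ if $pn_k<i\le n_k$ for some $k$,
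and zero otherwise. Define $\nu$ in the same way using $q$.

If $x\in\spt\mu$, $L\ge2$ and $n_{k-1}<j\le pn_k-L$, then
$\spt\mu\cap B(x,2^{-j})\subset B(x,2^{-j-L})$. Hence $\mu$ is mean
$(\alpha,p)$-porous at every point of its support for all $\alpha<\frac12$.
Likewise, $\nu$ is mean $(\alpha,q)$-porous.

Let $n=n_k$ be large, and let $X_n$ and $Y_n$ be unions of intervals of $\cD_n$
with $\mu(X_n)\ge\frac12$ and $\nu(Y_n)\ge\frac12$. Inside each interval of
$\cD_{\lfloor pn\rfloor}$, the measure $\mu$ gives the same mass to all intervals
of $\cD_n$. So there is $I\in\cD_{\lfloor pn\rfloor}$ with
$|X_n\cap I|\ge|I|/2$. In the same way, there is
$J\in\cD_{n-\lfloor pn\rfloor+3}$ with $|Y_n\cap J|\ge|J|/2$. Now \eqref{lower}
gives $\|\one_{Y_n}\cF_h\one_{X_n}\|\ge\frac18$.
\end{example}

\section{Semiclassical measures are at most half porous}\label{semisection}

In this section we apply Lemma \ref{density} to eigenfunctions. The stable and
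unstable horocycles will play the roles of position and frequency.

Let $\cX=\Gamma\backslash\mathrm{PSL}_2(\R)$ be the unit tangent bundle of a
compact connected oriented hyperbolic surface, and let $m$ be the normalized
Liouville measure. The geodesic flow and the two horocycle flows are the right
actions of
\[
a_\tau=\begin{pmatrix}e^{\tau/2}&0\\0&e^{-\tau/2}\end{pmatrix},\qquad
n_b=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
\bar n_y=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
\]
They satisfy $n_ba_\tau=a_\tau n_{e^{-\tau}b}$ and
$\bar n_ya_\tau=a_\tau\bar n_{e^\tau y}$. By Furstenberg's theorem \cite{Fu}, $m$
is the only probability measure invariant under either horocycle flow. In
particular, all horocycles are dense.

Consider a sequence of normalized Laplace eigenfunctions $u$ with eigenvalues
$\frac14+s^2$, where $s\to\infty$. A probability measure $\mu$ on $\cX$ is a
\emph{semiclassical measure} if
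$\langle\mathrm{Op}_{1/s}(F)u,u\rangle\to\int F\,d\mu$ for all smooth symbols $F$
along such a sequence. It is invariant under the geodesic flow.

Let $\mu_x^+$ and $\mu_x^-$ be the leafwise measures which describe $\mu$ along
the curves $b\mapsto xn_b$ and $y\mapsto x\bar n_y$. They are Radon measures on
$\R$, defined up to constant factors for $x$ in a Borel set $\cX_0$ of full
measure. We need the following properties of $\mu_x^+$ and their analogues for
$\mu_x^-$ (see \cite[Sections 6 and 7]{EL}):
\begin{itemize}
\item[(L1)] If $x\in\cX_0$, then $0\in\spt\mu_x^+$. If also $xn_b\in\cX_0$, then
$\mu_{xn_b}^+$ is proportional to the translate of $\mu_x^+$ by $-b$.
\item[(L2)] If $\mu(S)=0$, then $\mu_x^+(\{b:xn_b\in S\})=0$ for $\mu$-almost all
$x$.
\item[(L3)] Given $\tau$, the measure $\mu_{xa_\tau}^+$ is proportional to the
image of $\mu_x^+$ under $b\mapsto e^{-\tau}b$ for $\mu$-almost all $x$.
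\end{itemize}
Define
\[
P^\pm=\{x\in\cX_0:\mu_x^\pm\text{ is mean porous at }0\},\quad
Z=\{x\in\cX_0:\spt\mu_x^+=\{0\}\}.
\]

\begin{theorem}\label{semi}
Every semiclassical measure $\mu$ satisfies the following:
\begin{enumerate}
\item $\mu(P^+)+\mu(P^-)\le1$,
\item $\mu(\{x:\text{the geodesic through $x$ is dense in }\cX\})\ge\frac12$ and
\item $\mu\ge\mu(Z)\,m$.
\end{enumerate}
\end{theorem}

\begin{remark}
Up to a null set, $Z$ is the union of the ergodic components of zero entropy
\cite[Theorem 7.6]{EL}. So it contains the closed geodesics. Claim (2) implies
the full support theorem of \cite{DJ}, which we do not use. For quantized cat
maps there are limits which are half Lebesgue measure and half a periodic orbit
\cite{FND}, and these give equality in the analogues of all three claims. On
surfaces the conjecture of \cite{RS} predicts that $\mu=m$, which we do not
prove.
\end{remark}

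The proof is based on three lemmas. The first one shows that, in contrast to the
example in \cite[Section 4]{BJ}, mean porosity of a leafwise measure always comes
from actual gaps in its support.

\begin{lemma}\label{gaps}
For $\mu$-almost all $x$, the following are equivalent: $x\in P^+$; the set
$\R\setminus\spt\mu_x^+$ is non-empty; the set $\R\setminus\spt\mu_x^+$ is wide.
The same holds for $P^-$ and $\mu_x^-$.
\end{lemma}

\begin{proof}
For rational $\alpha,\varepsilon>0$, let
$Q_{\alpha,\varepsilon}=\{x:\por(\mu_x^+,0,1,\varepsilon)\ge\alpha\}$ and
$Q_\alpha=\bigcap_\varepsilon Q_{\alpha,\varepsilon}$. If $x\in Q_\alpha$, then by
compactness $B(0,1)\setminus\spt\mu_x^+$ contains an interval of length $\alpha$.
Conversely, if $\spt\mu_x^+$ does not contain $B(0,1)$, then $x\in Q_\alpha$ for
some $\alpha$.

Let $Tx=xa_{\log2}$. By (L3), we have
$\por(\mu_x^+,0,2^j,\varepsilon)=\por(\mu_{T^jx}^+,0,1,\varepsilon)$ for all
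$j\in\mathbb Z$. According to Birkhoff's theorem, both the forward and the
backward frequency of visits to a set equal the conditional expectation of its
indicator with respect to the $T$-invariant sets. For $Q_{\alpha,\varepsilon}$
these expectations decrease to that for $Q_\alpha$ as $\varepsilon\downarrow0$.
Hence, almost surely, $x\in P^+$ if and only if the orbit of $x$ visits some
$Q_\alpha$ with positive frequency. Almost surely, this happens as soon as the
orbit visits $Q_\alpha$ once, and such a visit occurs for some $\alpha$ precisely
when $\spt\mu_x^+\ne\R$. In that case the visits at times $j\to+\infty$ show that
the complement of the support is wide. For $\mu_x^-$ we replace $T$ by $T^{-1}$.
\end{proof}

We now recall some standard representation theory \cite{GGP}. For $s>0$, the
principal series representation $\varrho$ on $L^2(\R)$ is determined by
\begin{gather*}
\varrho(n_b)v(t)=v(t-b),\qquad
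\varrho(a_\tau)v(t)=e^{-(1/2+is)\tau}v(e^{-\tau}t),\\
\varrho(\bar n_y)v(t)=|1-yt|^{-1-2is}\,v\Bigl(\frac t{1-yt}\Bigr).
\end{gather*}
Let $\mathsf A$, $\mathsf N$ and $\bar{\mathsf N}$ be the generators of $a_\tau$,
$n_b$ and $\bar n_y$. Set $\mathsf K=\mathsf N-\bar{\mathsf N}$ and
$\mathsf E_\pm=-\mathsf A\pm\frac i2(\mathsf N+\bar{\mathsf N})$. Thus
$\mathsf K$ acts as $-(1+t^2)\partial_t-(1+2is)t$. The functions
\[
e_j(t)=\pi^{-1/2}(1+t^2)^{-1/2-is}e^{2ij\arctan t},\qquad j\in\mathbb Z,
\]
form an orthonormal basis, and
\begin{equation}\label{ladder}
\mathsf Ke_j=-2ij\,e_j,\qquad\mathsf E_\pm e_j=(\tfrac12+is\pm j)\,e_{j\pm1}.
\end{equation}
The eigenfunction $u$ generates a copy of $\varrho$. In other words, there is a
linear isometry $v\mapsto\Phi_v$ from $L^2(\R)$ into $L^2(\cX,m)$ such that
$\Phi_{e_0}=u$ and $\Phi_{\varrho(\gamma)v}(x)=\Phi_v(x\gamma)$ for all
$\gamma\in\mathrm{PSL}_2(\R)$. We suppress the dependence on $s$ and write
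\[
\cB_F(v,v')=\int F\,\Phi_v\overline{\Phi_{v'}}\,dm.
\]

A smooth function $F$ on $\cX$ has \emph{weight $k$} if $\mathsf KF=-2ikF$. Such
functions span a dense subspace of $C(\cX)$, and they satisfy
\begin{equation}\label{lift}
\int F\,d\mu=\lim_{s\to\infty}\cB_F(e_0,e_k).
\end{equation}
This is the description of semiclassical measures in \cite{Z,W,L1}. It reflects
the fact that $\Phi_{e_{\pm k}}=(1+o(1))(is)^{-k}\mathsf E_\pm^ku$ for $k\ge0$, so
that the right-hand side is the limit of matrix elements of a differential
operator with symbol $F$. Depending on conventions, \eqref{lift} gives the
semiclassical measure or its image under the reversal of directions. Theorem
\ref{semi} is invariant under this reversal.

The next lemma shows that $\mu$ may also be read off from wave packets whose
width is anywhere between $1/s$ and $1$. Fix $v\in C_c^\infty(\R)$ with
$\|v\|=1$, and let $v^\ell(t)=\ell^{-1/2}v(t/\ell)$.

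\begin{lemma}\label{packets}
If $F$ has weight $k$, $s\ge1$ and $0<\ell\le1$, then
\[
|\cB_F(v^\ell,v^\ell)-\cB_F(e_0,e_k)|\le C\Bigl(\ell+\frac1{s\ell}\Bigr),
\]
where $C$ depends only on $F$ and $v$.
\end{lemma}

\begin{proof}
We have $\cB_F(e_j,e_{j'})=0$ unless $j'=j+k$. Put $\beta_j=\cB_F(e_j,e_{j+k})$.
The integral of $\mathsf E_+(F\Phi_{e_j}\overline{\Phi_{e_{j+k+1}}})$ is zero. By
\eqref{ladder}, this means that
\[
(\tfrac12+is+j)\beta_{j+1}-(\tfrac12+is+j+k)\beta_j
=-\cB_{\mathsf E_+F}(e_j,e_{j+k+1}).
\]
Hence $|\beta_{j+1}-\beta_j|\le C/s$ and $|\beta_j-\beta_0|\le C|j|/s$. Writing
$v^\ell=\sum_jc_je_j$, we get
\[
\cB_F(v^\ell,v^\ell)=\sum_jc_j\overline{c_{j+k}}\,\beta_j
=\beta_0\langle e^{2ik\arctan t}v^\ell,v^\ell\rangle
+O(s^{-1}\|\mathsf Kv^\ell\|).
\]
The inner product is $1+O(\ell)$, and $\|\mathsf Kv^\ell\|\le C(\ell^{-1}+s\ell)$.
\end{proof}

The following lemma is the core of the argument. We follow the mass
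$|\Phi_g|^2$ along geodesics for a time of about $\log s$. At the beginning of
this time the mass detects the position of $g$, and at the end it detects the
frequency of $g$. We use the notation $M_yg(t)=e^{2\pi iyt}g(t)$.

\begin{lemma}\label{coupling}
There are measures $\Lambda_g$ on $\cX\times\cX$, $g\in L^2(\R)$, of total mass
$\|g\|^2$ with the following properties.
\begin{itemize}
\item[(a)] For each Borel set $S$, the map $g\mapsto\Lambda_g(S)^{1/2}$ is a
seminorm.
\item[(b)] $\Lambda_{M_yg}$ is the image of $\Lambda_g$ under
$(z,z')\mapsto(z,z'\bar n_{-y})$.
\item[(c)] For all $F\in C(\cX)$,
\begin{align*}
\int F(z)\,d\Lambda_g(z,z')&=\iint F(xn_{-b})\,|g(b)|^2\,db\,d\mu(x),\\
\int F(z')\,d\Lambda_g(z,z')&=\iint F(x\bar n_{-y})\,|\hat g(y)|^2\,dy\,d\mu(x).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda=s/\pi$ and $\tau=\log\lambda$. Passing to a subsequence, we may
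assume that the limits
\[
\langle T_Fg,g'\rangle=\lim_{s\to\infty}\int F(x,xa_\tau)\,
\Phi_g(x)\overline{\Phi_{g'}(x)}\,dm(x)
\]
exist for all $F\in C(\cX\times\cX)$ and $g,g'\in L^2(\R)$. Here
$\|T_F\|\le\|F\|_\infty$, $T_1$ is the identity, and $T_F\ge0$ if $F\ge0$. Let
$\Lambda_g$ be the measure representing $F\mapsto\langle T_Fg,g\rangle$. For each
Borel set $S$, the map $g\mapsto\Lambda_g(S)$ is a non-negative quadratic form,
which gives (a).

The formula for $\varrho(\bar n_y)$ shows that
$\varrho(\bar n_{y/\lambda})g\to M_yg$ in $L^2(\R)$. Moreover, by the invariance
of $m$,
\[
\int F(x,xa_\tau)|\Phi_g(x\bar n_{y/\lambda})|^2\,dm
=\int F(x\bar n_{-y/\lambda},xa_\tau\bar n_{-y})|\Phi_g(x)|^2\,dm.
\]
Letting $s\to\infty$ proves (b). In the same way, the identity
$n_{-b}a_\tau=a_\tau n_{-b/\lambda}$ gives:
\begin{itemize}
\item[(b$'$)] $\Lambda_{g(\cdot-b)}$ is the image of $\Lambda_g$ under
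$(z,z')\mapsto(zn_{-b},z')$.
\end{itemize}

Suppose that $F$ depends only on $z$. By (b), the operator $T_F$ commutes with
all $M_y$. So it is multiplication by a function $\Theta_F$ with
$\|\Theta_F\|_\infty\le\|F\|_\infty$. By (b$'$), we have
$\Theta_F(\cdot+b)=\Theta_{F(\cdot\,n_{-b})}$ almost everywhere. Since $F$ is
uniformly continuous, $\Theta_F$ has a continuous representative. Now
$F\mapsto\Theta_F(0)$ is a probability measure $\mu'$, and the first formula in
(c) holds with $\mu'$ in place of $\mu$. If $F$ depends only on $z'$, then $T_F$
commutes with translations, so it is a Fourier multiplier. The same reasoning
gives the second formula with some probability measure $\mu''$.

It remains to identify these measures. Let $F$ have weight $k$. Lemma
\ref{packets} and \eqref{lift} imply that
\[
\int F(z)\,d\Lambda_{v^\ell}=\lim_{s\to\infty}\cB_F(v^\ell,v^\ell)
=\int F\,d\mu+O(\ell).
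\]
Letting $\ell\to0$ gives $\mu'=\mu$. Next, $\varrho(a_{-\tau})v^L$ equals
$v^{L/\lambda}$ up to a unimodular constant. Hence
\[
\int F(z')\,d\Lambda_{v^L}=\lim_{s\to\infty}\cB_F(v^{L/\lambda},v^{L/\lambda})
=\int F\,d\mu+O(1/L).
\]
As $L\to\infty$, the densities $|\widehat{v^L}|^2$ tend weakly to $\delta_0$, and
so $\mu''=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semi}]
We may assume that Lemma \ref{gaps} holds at all points of $\cX_0$. For
$x\in\cX_0$ and $b,y\in\R$, put
\[
\sigma^+(xn_{-b})=b+\spt\mu_x^+\quad\text{and}\quad
\sigma^-(x\bar n_{-y})=y+\spt\mu_x^-.
\]
By (L1), these sets are well defined, $b\in\sigma^+(xn_{-b})$ and
$y\in\sigma^-(x\bar n_{-y})$. For an open set $U\subset\R$, let $S^\pm(U)$ be the
set of points where $\sigma^\pm$ is defined and does not meet $U$. This set, like
the others below, is analytic and hence universally measurable. Lemma
\ref{coupling}(c) gives
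\begin{equation}\label{null}
\begin{split}
\Lambda_\varphi(S^+(U)\times\cX)&=0\quad\text{if }\spt\varphi\subset U,\\
\Lambda_\psi(\cX\times S^-(U))&=0\quad\text{if }\spt\hat\psi\subset U.
\end{split}
\end{equation}

To prove (1), let $\widetilde P^+=\{xn_{-b}:x\in P^+,\ b\in\R\}$ and
$\widetilde P^-=\{x\bar n_{-y}:x\in P^-,\ y\in\R\}$. Fix $g\in\cS$ with $\|g\|=1$
and $\delta>0$. Consider the pairs $(I,W)$, where $I$ is an open interval with
rational endpoints and $W$ is a finite union of such intervals. Let $(I_i,W_i)$,
$i=1,2,\dots$, be those pairs for which there is a decomposition
\[
g=\varphi_i+\psi_i+r_i,\qquad\spt\varphi_i\subset I_i,\quad
\spt\hat\psi_i\subset W_i,\quad\|r_i\|_*<\delta.
\]
If $(z,z')\in\widetilde P^+\times\widetilde P^-$, then by Lemma \ref{gaps} the
complement of $\sigma^+(z)$ contains an interval and the complement of
$\sigma^-(z')$ is wide. By Lemma \ref{density}, the sets
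$S^+(I_i)\times S^-(W_i)$ therefore cover $\widetilde P^+\times\widetilde P^-$.
Replace them by disjoint subsets $S_i$ with the same union. From \eqref{null},
Lemma \ref{coupling}(a) and \eqref{hermite} we get
\[
\Lambda_g(S_i)=\Lambda_{r_i}(S_i)\le\delta^2\sum_k(1+k)^{-2}\Lambda_{\chi_k}(S_i).
\]
Summing over $i$ gives $\Lambda_g(\widetilde P^+\times\widetilde P^-)\le2\delta^2$.
As $\delta$ is arbitrary, this measure is zero. By Lemma \ref{coupling}(c),
\[
\mu(P^+)+\mu(P^-)\le\Lambda_g(\widetilde P^+\times\cX)
+\Lambda_g(\cX\times\widetilde P^-)\le1.
\]

For (2), let $O$ and $O'$ be non-empty open subsets of $\cX$ with
$\overline{O'}\subset O$, and consider a point $x$ whose geodesic avoids $O$. The
geodesic of $xn_b$ is forward asymptotic to that of $x$, so it eventually avoids
$O'$. Thus $xn_b$ is not recurrent if it lies in $O'$. By the Poincar\'e
recurrence theorem and (L2), the open set $\{b:xn_b\in O'\}$ has zero
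$\mu_x^+$-measure for $\mu$-almost all such $x$. This set is non-empty because
horocycles are dense, and Lemma \ref{gaps} gives $x\in P^+$. Reversing time, we
also get $x\in P^-$. Let $O$ run through a countable base. Then almost every
point whose geodesic is not dense belongs to $P^+\cap P^-$, and
$\mu(P^+\cap P^-)\le\frac12$ by (1).

Finally, we prove (3). For $J\subset\R$, let $Z_J=\{xn_{-b}:x\in Z,\ b\in J\}$.
Since $\sigma^+(xn_{-b})=\{b\}$ for $x\in Z$, disjoint intervals $J$ give
disjoint sets $Z_J$, and Lemma \ref{coupling}(c) yields
\begin{equation}\label{atoms}
\Lambda_w(Z_J\times\cX)=\mu(Z)\int_J|w|^2\quad\text{for all }w\in L^2(\R).
\end{equation}
Define measures on $\cX$ by $\kappa_g(S)=\Lambda_g(Z_\R\times S)$. Fix $y\in\R$
and $g$ with $\|g\|=1$. Divide $\R$ into intervals $J_i$ of length $\eta$, pick
$b_i\in J_i$, and put $w_i=M_yg-e^{2\pi iyb_i}g$. By Lemma \ref{coupling}(a) and
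\eqref{atoms}, every Borel set $S\subset\cX$ satisfies
\[
\bigl|\Lambda_{M_yg}(Z_{J_i}\times S)^{1/2}-\Lambda_g(Z_{J_i}\times S)^{1/2}\bigr|^2
\le\int_{J_i}|w_i|^2\le(2\pi y\eta)^2\int_{J_i}|g|^2.
\]
The triangle inequality in $\ell^2$ gives
$|\kappa_{M_yg}(S)^{1/2}-\kappa_g(S)^{1/2}|\le2\pi|y|\eta$. Letting $\eta\to0$, we
see that $\kappa_{M_yg}=\kappa_g$. By Lemma \ref{coupling}(b), this means that
$\kappa_g$ is invariant under the flow $\bar n_y$. Its total mass is $\mu(Z)$, so
$\kappa_g=\mu(Z)m$ by Furstenberg's theorem. As $\kappa_g$ is at most the second
marginal of $\Lambda_g$, we obtain
\[
\mu(Z)\int F\,dm\le\iint F(x\bar n_{-y})\,|\hat g(y)|^2\,dy\,d\mu(x)
\]
for all non-negative $F\in C(\cX)$. Letting $|\hat g|^2$ tend weakly to
$\delta_0$ completes the proof.
\end{proof}

\end{document}
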